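\documentclass[11pt, reqno]{amsart}

\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\uS}{\overline{\mathrm{Sdim}}}
\newcommand{\lS}{\underline{\mathrm{Sdim}}}
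\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}

\title[Calabi--Yau dimension in arbitrary characteristic]{Calabi--Yau dimension and semiorthogonal decompositions in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a fractional Calabi--Yau semiorthogonal component of the derived category of a smooth proper variety $X$ has dimension between $0$ and $\dim X$, over a field of any characteristic. This settles a problem of Kuznetsov. We also extend the theorems of Brav, Gao, and Wang on the dimension and Hochschild invariants of fractional Calabi--Yau categories to every characteristic, without assuming Hodge-to-de Rham degeneration. The proofs rest on a vanishing theorem for traces of nilpotent morphisms, which we obtain from algebraic $\rK$-theory.
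\end{abstract}

\maketitle

\section{Introduction}

Let $\bk$ be a field. A smooth and proper $\bk$-linear category $\cC$ has a Serre functor $\rS_{\cC}$, which for the category $\Perf(X)$ of perfect complexes on a smooth proper variety is
\begin{equation*}
\rS_{\Perf(X)} = (- \otimes \omega_X)[\dim X].
\end{equation*}
A nonzero $\cC$ is \emph{fractional Calabi--Yau of dimension $\delta = p/q$} if $\rS_{\cC}^q \cong [p]$ with $q > 0$, and \emph{Calabi--Yau} if this holds with $q = 1$. Examples include the derived categories of Dynkin quivers and the nontrivial semiorthogonal components of Fano hypersurfaces \cite{kuznetsov-CY}.

For $\delta$ to deserve the name of a dimension, it should be nonnegative, and it should be at most the dimension of any variety in which the category occurs. For a Calabi--Yau admissible subcategory of $\Perf(X)$, Kuznetsov proved that $\delta \leq \dim X$ and conjectured that $\delta \geq 0$ \cite[\S5]{kuznetsov-CY}. His proof uses the class in Hochschild homology defined by an isomorphism $\rS \cong [\delta]$. There is no such class in the fractional case, which is recorded as an open problem in \cite[\S2]{kuznetsov-rationality}. Our first result solves this problem over all fields.

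\begin{theorem}
\label{theorem-intro}
Let $X$ be a smooth proper variety over an arbitrary field. If an admissible subcategory of $\Perf(X)$ is fractional Calabi--Yau of dimension $\delta$, then
\begin{equation*}
0 \leq \delta \leq \dim X.
\end{equation*}
\end{theorem}

The ambient category need not come from a variety. Elagin and Lunts \cite{elagin-lunts} attach to every nonzero smooth proper category a lower and an upper Serre dimension, $\lS(\cC)$ and $\uS(\cC)$, which measure the shifts produced by high powers of $\rS_{\cC}$ (see \S\ref{subsection-serre-dimension}). Both equal $\delta$ in the fractional Calabi--Yau case. We deduce Theorem~\ref{theorem-intro} from the following statement, whose first inequality is \cite[Conjecture 5.9]{elagin-lunts}.

\begin{theorem}
\label{theorem-serre-dimension}
Let $\cC$ be a smooth proper category over an arbitrary field, and let $\cA \subset \cC$ be a nonzero admissible subcategory. Then
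\begin{equation*}
0 \leq \uS(\cC) \qquad \text{and} \qquad \lS(\cA) \leq \uS(\cC).
\end{equation*}
\end{theorem}

The same method describes the fractional Calabi--Yau categories themselves. Call $\cC$ \emph{indecomposable} if it is not a completely orthogonal sum of two nonzero subcategories.

\begin{theorem}
\label{theorem-fCY}
Let $\cC$ be a smooth proper category over an arbitrary field $\bk$, which is fractional Calabi--Yau of dimension $\delta$.
\begin{enumerate}
\item \label{fCY-bounds} $\HH^j(\cC) = 0$ unless $0 \leq j \leq 2\delta$, and $\HH_i(\cC) = 0$ unless $|i| \leq \delta$.
\item \label{fCY-etale} $\HH^0(\cC)$ is a finite \'etale $\bk$-algebra.
\item \label{fCY-zero} If $\delta = 0$, then $\cC \simeq \Perf(A)$ for a separable $\bk$-algebra $A$.
\item \label{fCY-strict} If $\cC$ is indecomposable, then every fractional Calabi--Yau admissible subcategory $\cA \subsetneq \cC$ has dimension strictly less than $\delta$.
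\end{enumerate}
\end{theorem}

The closest earlier work is that of Brav, Gao, and Wang \cite{BGW}. In characteristic zero they prove that $\delta \geq 0$, together with parts \eqref{fCY-bounds}--\eqref{fCY-zero}. In positive characteristic they treat Calabi--Yau categories over a perfect field whose Hodge-to-de Rham spectral sequence degenerates, and they further need $\mathrm{char}(\bk) > \delta$ for \eqref{fCY-bounds} and $\mathrm{char}(\bk) > 2\delta - 2$ for \eqref{fCY-etale}. We take from their paper the strategy of playing Serre duality against the vanishing of traces, in particular on the diagonal bimodule. Two steps of their argument are unavailable in general. They prove trace vanishing with the cyclotomic Frobenius, whose injectivity comes from degeneration. They reach the fractional case through a cyclic Calabi--Yau cover, which need not be smooth when its order is divisible by the characteristic.

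We replace the cyclic cover by the tensor algebra of a bimodule. This is the noncommutative analogue of the total space of a line bundle, and it is smooth in all characteristics. It is usually not proper, so we need a trace theorem which does not assume properness.

\begin{theorem}
\label{theorem-trace}
Let $B$ be a smooth dg algebra over an arbitrary field, with $\rH^i(B) = 0$ for $i \ll 0$. Then every nilpotent endomorphism of a perfect $B$-module has trace zero in $\HH_0(B)$.
\end{theorem}

This is \cite[Theorem 1.3(ii)]{BGW} when $B$ is proper and $\mathrm{char}(\bk) = 0$. For finite-dimensional algebras it goes back to Lenzing \cite{lenzing}, where one can filter a module by the kernels of the powers of the endomorphism. In our situation $\Perf(B)$ comes with no t-structure, so this filtration is missing. We show that its consequence for $\rK_0$ holds nonetheless (Theorem~\ref{theorem-K}). The proof uses the theorem of Land and Tamme on pullbacks \cite{land-tamme} and does not involve the Frobenius.

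\subsection*{Organization of the paper}
Conventions and standard results are collected in \S\ref{section-preliminaries}. The $\rK$-theoretic argument occupies \S\ref{section-K}. In \S\ref{section-traces} we derive Theorem~\ref{theorem-trace} and a twisted form of it, from which Theorems~\ref{theorem-intro}--\ref{theorem-fCY} follow in \S\ref{section-fCY}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries on smooth and proper categories}
\label{section-preliminaries}

This section fixes notation and states the known results that we use. We refer to \cite{keller} for background on dg categories.

\subsection{Conventions}
A \emph{$\bk$-linear category} is a small idempotent-complete pretriangulated dg category over $\bk$. Gradings are cohomological, modules are right modules, tensor products of modules are derived, and an unadorned $\otimes$ is over $\bk$. We write $\Hom = \rH^0 \RHom$. A complex \emph{lies in degrees $\geq m$} if its cohomology vanishes in degrees $< m$.

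A dg algebra $A$ is \emph{smooth} if it is perfect over $A^e = A^{\op} \otimes A$, and \emph{proper} if its total cohomology is finite-dimensional. A smooth proper category is one of the form $\Perf(A)$ with $A$ smooth and proper. This class contains $\Perf(X)$ for $X$ smooth and proper, and it is closed under passing to admissible subcategories \cite{toen-vaquie, lunts-schnurer}.

For smooth proper $\cA = \Perf(A)$ and $\cC = \Perf(A')$, functors and natural transformations are by definition the objects and morphisms of the smooth proper category
\begin{equation*}
\Fun(\cA, \cC) = \Perf(A^{\op} \otimes A').
\end{equation*}
In particular $\HH^j(\cA) = \Hom(\id_{\cA}, \id_{\cA}[j])$. The Serre functor $\rS_{\cA}$ is the autoequivalence given by the linear dual bimodule $A^{\vee}$ \cite{shklyarov-serre}. Since $(A^{\op} \otimes A')^{\vee} \simeq A^{\vee} \otimes A'^{\vee}$, the Serre functor of the functor category is
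\begin{equation}
\label{serre-fun}
\rS_{\Fun(\cA, \cC)}(F) = \rS_{\cC} \circ F \circ \rS_{\cA}.
\end{equation}
We also have
\begin{equation}
\label{HH-duality}
\Hom(\id_{\cA}[-i], \rS_{\cA}) \cong \HH_i(\cA)^{\vee} \cong \HH_{-i}(\cA),
\end{equation}
where the first isomorphism is adjunction and the second is \cite{shklyarov-HRR}.

\subsection{Serre dimension}
\label{subsection-serre-dimension}
Let $\cC = \Perf(A)$ be smooth and proper. For an endofunctor $\Phi = - \otimes_A M$, set
\begin{equation*}
e(\Phi) = \inf \{ i \mid \rH^i(M) \neq 0 \} \in \bZ \cup \{+\infty\}.
\end{equation*}
Each $E \in \cC$ is a summand of a finite extension of shifts of $A$. Hence there is a constant $c_E$, independent of $\Phi$, such that
\begin{equation}
\label{amplitude}
\RHom(E, \Phi(E)) \text{ lies in degrees } \geq e(\Phi) - c_E.
\end{equation}
The Serre dimensions of a nonzero $\cC$ are
\begin{equation*}
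\uS(\cC) = \limsup_{n \to \infty} \frac{-e(\rS_{\cC}^n)}{n}, \qquad
\lS(\cC) = \liminf_{n \to \infty} \frac{e(\rS_{\cC}^{-n})}{n}.
\end{equation*}
These are finite and independent of $A$ \cite{elagin-lunts}. The lower dimension is defined there through the top degree of $\RHom(A, \rS_{\cC}^n A)$, which equals $-e(\rS_{\cC}^{1-n})$ by Serre duality, so the definitions agree.

\subsection{Traces}
Let $A$ be any dg algebra, $M$ a bimodule, and $E$ a perfect module with dual $E^* = \RHom_A(E,A)$. The evaluation map $E^* \otimes E \to A$ induces
\begin{equation*}
\RHom_A(E, E \otimes_A M) \simeq (E^* \otimes E) \otimes_{A^e} M \longrightarrow A \otimes_{A^e} M = \HH(A, M).
\end{equation*}
The image $\tau(f) \in \HH_0(A,M)$ of $f \colon E \to E \otimes_A M$ is its \emph{trace}. It is natural in the pair $(A,M)$. For $M = A$ it is the class of $f$ as a Hochschild chain of length zero of $\Perf(A)$.

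If $A$ is smooth and proper, composing $\tau$ with the canonical map $\HH_0(A, A^{\vee}) \to \bk$ gives the \emph{Serre trace} $\tr \colon \Hom(E, \rS E) \to \bk$. Serre duality says that the pairing
\begin{equation}
\label{serre-pairing}
\Hom(E', \rS E) \times \Hom(E, E') \to \bk, \qquad (g, f) \mapsto \tr(g \circ f),
\end{equation}
is perfect.

\subsection{Algebraic K-theory}
\label{subsection-K}
A sequence $\cK \to \cP \to \cQ$ of $\bk$-linear categories is \emph{exact} if $\cK$ is a thick subcategory of $\cP$ and $\cQ$ is the idempotent completion of $\cP/\cK$. Tensoring with a $\bk$-linear category preserves exactness. We write $\rK$ for nonconnective $\rK$-theory and use the following standard facts; see \cite{BGT, weibel} for the first two and \cite{neeman} for the third.
\begin{itemize}
\item[(K1)] $\rK$ takes exact sequences to fiber sequences, is additive on semiorthogonal decompositions, and commutes with filtered colimits.
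\item[(K2)] An automorphism $u$ of an object has a class $[u] \in \rK_1$. If $\cK \to \cP \to \cQ$ is exact and $\alpha, \beta \colon Y \to Y'$ are morphisms of $\cP$ with cones in $\cK$, then the boundary $\partial \colon \rK_1(\cQ) \to \rK_0(\cK)$ sends $[\beta^{-1}\alpha]$ to $[\cone \alpha] - [\cone \beta]$, up to a universal sign.
\item[(K3)] Let $x$ be a central cocycle of degree $0$ in a dg algebra $\Lambda$. The kernel $\cK$ of $\Perf(\Lambda) \to \Perf(\Lambda[x^{-1}])$ is the thick subcategory generated by the cones of $x$ on free modules of rank one, and $\cK \to \Perf(\Lambda) \to \Perf(\Lambda[x^{-1}])$ is exact. The same holds for graded modules if $\Lambda$ has an additional grading for which $x$ is homogeneous.
\end{itemize}

\begin{lemma}
\label{lemma-residue}
Let $L$ be a field and $\cC \to \cC'$ a functor of $L$-linear categories. If the map $\rK_{j+1}(\cC \otimes_L L(t)) \to \rK_{j+1}(\cC' \otimes_L L(t))$ is surjective, then so is $\rK_j(\cC) \to \rK_j(\cC')$.
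\end{lemma}

\begin{proof}
Let $\cK$ be the kernel of $\Perf(L[t]_{(t)}) \to \Perf(L(t))$. The boundary map and the forgetful functor $\cK \to \Perf(L)$ give a homomorphism
\begin{equation*}
\rK_{j+1}(\cC \otimes_L L(t)) \to \rK_j(\cC \otimes_L \cK) \to \rK_j(\cC)
\end{equation*}
which is natural in $\cC$. It sends the product of $y \in \rK_j(\cC)$ with $[t] \in \rK_1(L(t))$ to $\pm y$, so it is surjective. The lemma follows.
\end{proof}

The last result we need is the $L$-linear form of \cite[Theorem 1.3]{land-tamme}; see also \cite[Remark 1.18]{land-tamme}. Diagrams of dg algebras are taken in the $\infty$-category obtained by inverting quasi-isomorphisms.

\begin{theorem}[Land--Tamme]
\label{theorem-LT}
Let $R_0 = R_1 \times_{R'} R_2$ be a homotopy pullback of dg algebras over a field $L$. There is a commutative square of dg $L$-algebras
\begin{equation*}
\xymatrix{
R_0 \ar[r] \ar[d] & R_2 \ar[d] \\
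R_1 \ar[r] & T
}
\end{equation*}
and a morphism $T \to R'$ whose composite with this square is the pullback square, with the following properties. The underlying square of complexes is the canonical one with $T \simeq R_1 \otimes_{R_0} R_2$. Every invariant of $L$-linear categories which takes exact sequences to fiber sequences takes the square to a cartesian square.
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{K-theory and coconnected algebras}
\label{section-K}

Throughout this section, $B$ is a smooth dg $\bk$-algebra with $\rH^i(B) = 0$ for $i \ll 0$, and $L$ denotes an arbitrary extension field of $\bk$.

\begin{definition}
A dg $L$-algebra $R$ is \emph{coconnected} if it lies in degrees $\geq 0$ and $\rH^0(R) = L$. A morphism of coconnected algebras has \emph{level $\geq m$} if its cone lies in degrees $\geq m$.
\end{definition}

For instance, the unit $L \to R$ always has level $\geq 1$. The section is devoted to the following result.

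\begin{theorem}
\label{theorem-K}
For every coconnected $\bk$-algebra $R$, the map $\rK_0(B) \to \rK_0(B \otimes R)$ is surjective.
\end{theorem}

When a bounded t-structure is available, statements of this kind are forms of the theorem of the heart; see \cite{barwick, burklund-levy}. Our proof has three steps. We first treat split morphisms whose level exceeds a constant depending only on $B$. Theorem~\ref{theorem-LT} then lets us lower the level by one, at the price of raising the $\rK$-theoretic degree by one. Since the constant does not depend on $L$, we can finally return to $\rK_0$ by Lemma~\ref{lemma-residue}.

\subsection{Cell structures}
An \emph{ordered cell module} over $R$ is a dg module which is free as a graded module on a well-ordered homogeneous basis $(v_\alpha)$, such that the degrees $|v_\alpha|$ are nondecreasing and each $dv_\alpha$ lies in the span of the earlier basis elements. Such a module is the filtered union of the dg submodules spanned by finite subsets of the basis.

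\begin{lemma}
\label{lemma-cells}
Let $R$ be a coconnected $L$-algebra.
\begin{enumerate}
\item \label{cells-module} An $R$-module lying in degrees $\geq i$ is quasi-isomorphic to an ordered cell module with basis in degrees $\geq i$.
\item \label{cells-tensor} If a right module $V$ lies in degrees $\geq i$ and a left module $W$ lies in degrees $\geq j$, then $V \otimes_R W$ lies in degrees $\geq i + j$.
\item \label{cells-algebra} Let $R \to R'$ be a morphism of level $\geq m \geq 1$ which has a retraction up to homotopy. Then it is equivalent to an inclusion $R \subset R' = R \oplus Q$, where $Q$ is a dg ideal whose terms vanish in degrees $< m$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{cells-module} Let $V$ be the module, and suppose given $V' \to V$ whose cone $C$ lies in degrees $\geq j$. Choose cocycles representing a basis of $\rH^j(C)$, and attach to $V'$ one free generator of degree $j$ for each of them. This gives a factorization $V' \subset V'' \to V$ for which $V''/V'$ lies in degrees $\geq j$ and $\rH^j(V''/V') \to \rH^j(C)$ is bijective. So the cone $C'$ of $V'' \to V$ still lies in degrees $\geq j$, and $\rH^j(C) \to \rH^j(C')$ is zero. After repeating this countably many times, the cone lies in degrees $\geq j+1$. Start with $V' = 0$ and $j = i$, and let $j$ tend to infinity.

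\eqref{cells-tensor} By \eqref{cells-module}, the tensor product has an exhaustive well-ordered filtration whose quotients are shifts $W[-l]$ with $l \geq i$.

\eqref{cells-algebra} The procedure in \eqref{cells-module} works equally with free algebra generators of degree $j \geq 1$. Indeed, if we adjoin them to a nonnegatively graded algebra equal to $L$ in degree $0$, the quotient of the new algebra by the old vanishes in degrees $< j$ and has the generators as a basis in degree $j$. Apply it first to $L \to R$ and then to $R \to R'$. We obtain a cofibration $R \subset R'$ of cofibrant dg algebras which is bijective in degrees $< m$. By the homotopy extension property it has a strict retraction, and we let $Q$ be the kernel.
\end{proof}

\subsection{Morphisms of high level}

\begin{proposition}
\label{proposition-high-level}
There is an integer $m_0 \geq 2$, depending only on $B$, with the following property. For every $L$ and every morphism $R \to R'$ of coconnected $L$-algebras of level $\geq m_0$ which has a retraction, the map $\rK_0(B \otimes R) \to \rK_0(B \otimes R')$ is surjective.
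\end{proposition}

We begin by specifying the constant. Choose $a \geq 1$ such that $B$ lies in degrees $\geq -a$. By smoothness, choose $N$ such that the diagonal bimodule is a summand of an iterated extension of $N$ shifts of the free bimodule $B \otimes B$. Put
\begin{equation*}
c_1 = 0, \quad c_{i+1} = 3c_i + a + 2, \quad s = 2c_N + a, \quad M = 8s+1, \quad m_0 = M+1.
\end{equation*}

Let $R' = R \oplus Q$ be as in Lemma~\ref{lemma-cells}\eqref{cells-algebra}, with $m = m_0$. Let $x$ be a central variable of cohomological degree $0$ and of weight $1$, and consider the weight-graded subalgebras
\begin{equation*}
\bR_\infty = R[x] \quad \subset \quad \bR_M = R[x] \oplus x^M Q[x] \quad \subset \quad \bR_1 = R[x] \oplus x Q[x]
\end{equation*}
of $R'[x]$. For $l \in \{1, M, \infty\}$, let $\cP_l$ be the category of perfect weight-graded modules over $B \otimes \bR_l$. We write $Y_w$ for the weight $w$ part of $Y$, and define the twist by $Y(j)_w = Y_{w+j}$, so that there is a morphism $x^j \colon Y \to Y(j)$. Inverting $x$ gives a functor
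\begin{equation*}
Y \longmapsto Y^{\circ} = \colim_w Y_w
\end{equation*}
from $\cP_1$ and $\cP_M$ to $\Perf(B \otimes R')$, and from $\cP_\infty$ to $\Perf(B \otimes R)$. We identify $Y(j)^{\circ}$ with $Y^{\circ}$ by means of $x^j$.

Let $P_w \in \cP_M$ be the free module on one generator of weight $w$ and degree $0$. For $c \geq 0$, let $\cW_c \subset \cP_M$ be the class of finite iterated extensions of the objects $P_w[-i]$ with $|w - i| \leq c$. The next two lemmas say that objects and morphisms over $B \otimes R'$ lift to $\cP_M$ with denominators bounded in terms of $B$ alone.

\begin{lemma}
\label{lemma-lift-morphisms}
If $Y, Y' \in \cW_c$ and $j \geq 2c + a$, then $\Hom(Y, Y'(j)) \to \Hom(Y^{\circ}, Y'^{\circ})$ is bijective.
\end{lemma}

\begin{proof}
We claim that $C_w = \cone(Y'_w \to Y'^{\circ})$ lies in degrees $> w - c - a$ for all $w$. It suffices to check this for $Y' = P_v[-i]$ with $i \geq v - c$. In this case
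\begin{equation*}
C_w \simeq
\begin{cases}
(B \otimes R')[-i] & \text{if } w < v, \\
(B \otimes Q)[-i] & \text{if } v \leq w < v + M, \\
0 & \text{if } w \geq v + M.
\end{cases}
\end{equation*}
The first complex lies in degrees $\geq v - c - a$ and the second in degrees $\geq v + m_0 - c - a$, which proves the claim.

For $Y = P_w[-i]$ with $i \leq w + c$, the cone of $\RHom(Y, Y'(j)) \to \RHom(Y^{\circ}, Y'^{\circ})$ is $C_{w+j}[i]$. By the claim it lies in degrees $> j - 2c - a \geq 0$. The cone therefore lies in positive degrees for all $Y \in \cW_c$.
\end{proof}

\begin{lemma}
\label{lemma-lift-objects}
Every $E \in \Perf(B \otimes R')$ is a summand of $Y^{\circ}$ for some $Y \in \cW_{c_N}$.
\end{lemma}

\begin{proof}
Let $\cV_1$ be the class of modules $B \otimes V$, where $V$ is an ordered cell module over $R'$ with finite basis. Let $\cV_{i+1}$ be the class of modules $W$ fitting into a triangle $W' \to W \to W''$ with $W' \in \cV_i$ and $W'' \in \cV_1$.

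We first show that every object of $\cV_i$ has the form $Y^{\circ}$ with $Y \in \cW_{c_i}$. For $i = 1$, write $dv_\alpha = \sum_{\beta < \alpha} v_\beta r_{\beta \alpha}$ in $V$. In $V[x^{\pm 1}]$ we have
\begin{equation*}
d(v_\alpha x^{|v_\alpha|}) = \sum_{\beta < \alpha} (v_\beta x^{|v_\beta|}) \cdot r_{\beta\alpha} x^{|v_\alpha| - |v_\beta|}.
\end{equation*}
The exponent $|v_\alpha| - |v_\beta| = |r_{\beta\alpha}| - 1$ is nonnegative, and it is at least $m_0 - 1 = M$ if $r_{\beta\alpha} \notin R$. So the elements $v_\alpha x^{|v_\alpha|}$ span a dg $\bR_M$-module, whose tensor product with $B$ is the required object of $\cW_0$. For the inductive step, let $W' = Y'^{\circ}$ and $W'' = Y''^{\circ}$ with $Y', Y'' \in \cW_{c_i}$. By Lemma~\ref{lemma-lift-morphisms}, the connecting map $W'' \to W'[1]$ lifts to $Y'' \to Y'(j)[1]$ with $j = 2(c_i + 1) + a$. The fiber of this lift belongs to $\cW_{c_i + j} = \cW_{c_{i+1}}$ and lifts $W$.

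It remains to show that $E$ is a summand of an object of $\cV_N$. Let $U$ be the $R'$-module underlying $E$. By the choice of $N$, the module $E$ is a summand of an iterated extension of $N$ shifts of $B \otimes U$. So it is enough to prove that any map from a perfect module $F$ to an iterated extension $Z$ of $i$ shifts of $B \otimes U$ factors through an object of $\cV_i$.

The cohomology of $U$ is bounded below, because that of $B \otimes R'$ is. The case $i = 1$ thus follows from Lemma~\ref{lemma-cells}\eqref{cells-module} and the compactness of $F$. For $i > 1$, take a triangle $Z' \to Z \to Z''$ in which $Z''$ is the last of the $i$ pieces. The composite $F \to Z''$ factors through some $W'' \in \cV_1$. The fiber $F'$ of $F \to W''$ is perfect and maps to $Z'$, and by induction this map factors through some $W' \in \cV_{i-1}$. Then $F \to Z$ factors through the homotopy pushout of $W' \leftarrow F' \to F$, which belongs to $\cV_i$.
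\end{proof}

There are two morphisms $\bR_M \to \bR_1$: the inclusion, and the composite $\bR_M \to \bR_\infty \subset \bR_1$ which kills $x^M Q[x]$. Let $\iota, \iota' \colon \cP_M \to \cP_1$ be the corresponding base change functors. They agree on objects with small annihilator, by an argument in the spirit of Maranda's theorem \cite{maranda}.

\begin{lemma}
\label{lemma-congruence}
If $T \in \cP_M$ and $x^{4s} \colon T \to T(4s)$ is zero, then $\iota T \cong \iota' T$.
\end{lemma}

\begin{proof}
Put $l = 4s$. For $Z \in \cP_1$, write $Z/x^j$ for the cone of $x^j \colon Z(-j) \to Z$. Suppose that $x^l$ is zero on $Z$. Reduction gives a morphism of triangles
\begin{equation*}
\xymatrix{
Z \ar[r] \ar@{=}[d] & Z/x^{2l} \ar[r] \ar[d]^{\rho_Z} & Z(-2l)[1] \ar[d]^{x^l = 0} \\
Z \ar[r] & Z/x^{l} \ar[r] & Z(-l)[1]
}
\end{equation*}
in which $Z \to Z/x^l$ is a split monomorphism. By the right square $\rho_Z$ factors through this monomorphism, and by the left square the resulting map $Z/x^{2l} \to Z$ is a split epimorphism. Thus $Z$ represents the image of $\Hom(-, \rho_Z)$, and is determined up to isomorphism by the morphism $\rho_Z$.

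This applies to $Z = \iota T$ and $Z = \iota' T$. Since $x$ is a nonzerodivisor in $\bR_1$, the functor $Z \mapsto Z/x^j$ is base change to $\bR_1/x^j\bR_1$. Since $M = 2l+1$, we have $x^M Q[x] \subset x^{2l}\bR_1$, so the two morphisms $\bR_M \to \bR_1$ are equal modulo $x^{2l}$. Hence $\rho_{\iota T}$ and $\rho_{\iota' T}$ are isomorphic.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{proposition-high-level}}]
We first prove that for every automorphism $u$ of an object $E \in \Perf(B \otimes R')$,
\begin{equation}
\label{K1-claim}
[u] \in \mathrm{im}\big(\rK_1(B \otimes R) \to \rK_1(B \otimes R')\big).
\end{equation}
Extending $u$ by the identity does not change its class, so by Lemma~\ref{lemma-lift-objects} we may assume $E = Y^{\circ}$ with $Y \in \cW_{c_N}$. By Lemma~\ref{lemma-lift-morphisms}, $u$ and $u^{-1}$ lift to morphisms $\alpha, \gamma \colon Y \to Y(s)$ satisfying $\gamma \alpha = \alpha \gamma = x^{2s}$, where we omit twists from the notation. Form the triangle
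\begin{equation*}
Y \xrightarrow{\ \alpha\ } Y(s) \xrightarrow{\ \pi\ } T \xrightarrow{\ \epsilon\ } Y[1].
\end{equation*}
We have $x^{2s}\pi = \pi\alpha\gamma = 0$, so the action of $x^{2s}$ on $T$ can be written as $\theta \epsilon$ for some $\theta$. We also have $\epsilon x^{2s} = \gamma\alpha\epsilon = 0$. Hence $x^{4s} = \theta\epsilon x^{2s}$ is zero on $T$. The same argument, applied to the identity in place of $u$, shows that $x^{4s}$ is zero on the cone $T_0$ of $x^s \colon Y \to Y(s)$.

Let $u'$ be the base change of $u$ along $R' \to R \to R'$, and let $\partial$ be the boundary map for the localization $\cP_1 \to \Perf(B \otimes R')$. By (K2), (K3), and Lemma~\ref{lemma-congruence},
\begin{equation*}
\partial [u] = \pm([\iota T] - [\iota T_0]) = \pm([\iota' T] - [\iota' T_0]) = \partial [u'].
\end{equation*}
So $[u] - [u']$ comes from $\rK_1(\cP_1)$. The algebras $\bR_\infty$ and $\bR_1$ vanish in negative weights and equal $R$ in weight $0$. Therefore the free modules of the various weights generate semiorthogonal decompositions of $\cP_\infty$ and $\cP_1$ with components $\Perf(B \otimes R)$, and $\rK(\cP_\infty) \to \rK(\cP_1)$ is an equivalence by (K1). It follows that $[u] - [u']$ comes from $\rK_1(B \otimes R)$. So does $[u']$, and this proves \eqref{K1-claim}.

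Now let $E \in \Perf(B \otimes R')$ be arbitrary. The hypotheses on $R \to R'$ are preserved by extending scalars to $L(t)$. Apply \eqref{K1-claim} to the automorphism $t$ of $E \otimes_L L(t)$. The natural homomorphism in the proof of Lemma~\ref{lemma-residue} sends the class of this automorphism to $\pm [E]$, so $[E]$ comes from $\rK_0(B \otimes R)$.
\end{proof}

\subsection{Lowering the level}
For a morphism $R \to R'$ of dg $L$-algebras, let $\rK^B(R, R')$ be the cofiber of $\rK(B \otimes R) \to \rK(B \otimes R')$. If the morphism has a retraction, then $\pi_j \rK^B(R,R')$ is the cokernel of the induced map on $\rK_j$.

\begin{lemma}
\label{lemma-factorization}
Let $R \to R'$ be a morphism of coconnected $L$-algebras of level $\geq m \geq 1$, and put $R_0 = R \times_{R'} R$. Then $R_0$ is coconnected, and the diagonal $R \to R_0$ has level $\geq m+1$ and has a retraction. Moreover, there is a factorization $R \to T \to R'$ such that:
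\begin{enumerate}
\item \label{factor-level} $T$ is coconnected and $T \to R'$ has level $\geq m$;
\item \label{factor-zero} $\cone(R \to R') \to \cone(T \to R')$ is zero on cohomology;
\item \label{factor-K} $\rK^B(R, T) \simeq \Sigma \rK^B(R, R_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C = \cone(R \to R')$. Both projections $p_1, p_2 \colon R_0 \to R$ have cone $C$ and are retractions of the diagonal. So the diagonal has cone $C[-1]$, which gives the first assertion.

Let $T \simeq R \otimes_{R_0} R$ be the algebra of Theorem~\ref{theorem-LT}, and map $R$ to it through the second factor. Consider the maps
\begin{equation*}
\cone(p_1) \longrightarrow \cone(R \to T) \longrightarrow C.
\end{equation*}
The composite is an equivalence, because $R_0$ is a pullback. Hence the second map is surjective on cohomology, which proves \eqref{factor-zero}. The cone of the first map is $D = \cone(p_1) \otimes_{R_0} \cone(p_2)$, which lies in degrees $\geq 2m$ by Lemma~\ref{lemma-cells}\eqref{cells-tensor}. Thus $\cone(R \to T) \simeq C \oplus D$ lies in degrees $\geq 1$, and $\cone(T \to R') \simeq D[1]$ lies in degrees $\geq 2m - 1 \geq m$. This proves \eqref{factor-level}.

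Finally, apply Theorem~\ref{theorem-LT} to the invariant $\rK(\Perf(B) \otimes -)$. It identifies $\rK^B(R,T)$ with the cofiber of the map $\rK(B \otimes R_0) \to \rK(B \otimes R)$ induced by $p_1$. As $p_1$ is a retraction of the diagonal, this cofiber is $\Sigma \rK^B(R, R_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem-K}}]
We prove the following statement by induction on $j$, for $1 \leq j \leq m_0 - 1$:
\begin{quote}
For every $L$ and every morphism $R \to R'$ of coconnected $L$-algebras of level $\geq m_0 - j$, we have $\pi_j \rK^B(R,R') = 0$.
\end{quote}
Iterating Lemma~\ref{lemma-factorization} gives a sequence $R = T_0 \to T_1 \to T_2 \to \cdots$ of coconnected algebras with compatible morphisms $T_i \to R'$ of level $\geq m_0 - j$. By part \eqref{factor-zero} of the lemma its colimit is $R'$. By part \eqref{factor-K},
\begin{equation*}
\pi_j \rK^B(T_i, T_{i+1}) \cong \pi_{j-1} \rK^B(T_i, T_i \times_{R'} T_i).
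\end{equation*}
The diagonal on the right has level $\geq m_0 - (j-1)$ and has a retraction. So the group vanishes, by Proposition~\ref{proposition-high-level} if $j = 1$ and by induction if $j > 1$. Hence $\pi_j \rK^B(R, T_i) = 0$ for all $i$, and the statement follows by passing to the colimit.

Now let $R$ be a coconnected $\bk$-algebra, $r = m_0 - 1$, and $L = \bk(t_1, \dots, t_r)$. The case $j = r$ shows that $\rK_r(B \otimes L) \to \rK_r(B \otimes R \otimes L)$ is surjective. The theorem follows by applying Lemma~\ref{lemma-residue} $r$ times.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Traces of nilpotent morphisms}
\label{section-traces}

We now prove Theorem~\ref{theorem-trace}, and then extend it to morphisms $E \to \Phi(E)$ for an endofunctor $\Phi$ of a smooth proper category.

\subsection{Endomorphisms}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem-trace}}]
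Let $z$ be a variable of degree $0$, and let $\cN$ be the kernel of $\Perf(B[z]) \to \Perf(B[z^{\pm 1}])$. By (K3) it is generated by $B[z]/z$. So $\cN \simeq \Perf(B \otimes R)$, where $R = \RHom_{\bk[z]}(\bk, \bk)$ is coconnected. Theorem~\ref{theorem-K} says that $\rK_0(\cN)$ is generated by the classes of perfect $B$-modules on which $z$ acts by zero.

Restriction of scalars is a functor $\cN \to \Perf(B)$, and $z$ is a natural endomorphism of it. Working with cofibrant modules, the formula
\begin{equation*}
f_0 \otimes f_1 \otimes \cdots \otimes f_n \longmapsto zf_0 \otimes f_1 \otimes \cdots \otimes f_n
\end{equation*}
thus defines a map from the Hochschild complex of $\cN$ to that of $\Perf(B)$. Composing with the Chern character $\rK_0(\cN) \to \HH_0(\cN)$ gives a homomorphism $\rK_0(\cN) \to \HH_0(B)$, which sends the class of an object to the trace of $z$ on it. By the first paragraph this homomorphism is zero.

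Let $f$ be an endomorphism of $E \in \Perf(B)$ which is nilpotent in the homotopy category, and put $E_f = \cone(z - f \colon E[z] \to E[z])$. As a $B$-module $E_f$ is isomorphic to $E$, with $z$ acting as $f$. In particular $E_f[z^{-1}] = 0$, so $E_f \in \cN$. We conclude that $\tau(f) = 0$.
\end{proof}

\begin{remark}
The boundedness hypothesis is necessary. The free algebra $B = \bk\langle y, h \rangle$ with $|y| = 0$, $|h| = -1$, and $dh = y^2$ is smooth, and $y$ is nilpotent in $\rH^0(B)$ but nonzero in $\HH_0(B) = \bk[y]/(y^2)$.
\end{remark}

\subsection{Twisted endomorphisms}
Let $\Phi$ be an endofunctor of a category $\calD$. A morphism $f \colon E \to \Phi(E)$ is \emph{nilpotent} if the composite
\begin{equation*}
f^{(n)} = \Phi^{n-1}(f) \circ \cdots \circ \Phi(f) \circ f \colon E \to \Phi^n(E)
\end{equation*}
vanishes for some $n$.

\begin{theorem}
\label{theorem-twisted}
Let $\calD$ be a smooth proper category, $\Phi$ an endofunctor of $\calD$, and $\eta \colon \Phi \to \rS_{\calD}$ a natural transformation.
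\begin{enumerate}
\item \label{twisted-bounded} If the sequence $e(\Phi^n)$ is bounded below, then $\tr(\eta_E \circ f) = 0$ for every nilpotent $f \colon E \to \Phi(E)$.
\item \label{twisted-divergent} If $e(\Phi^n) \to +\infty$, then $\eta_E = 0$ for every $E \in \calD$.
\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{twisted-bounded} Write $\calD = \Perf(A)$ and $\Phi = - \otimes_A M$ with $M$ a cofibrant perfect bimodule. The tensor algebra
\begin{equation*}
B = \bigoplus_{n \geq 0} M^{\otimes_A n}
\end{equation*}
has cohomology bounded below by hypothesis. It is smooth, since the first two terms of the exact sequence
\begin{equation*}
0 \to B \otimes_A M \otimes_A B \to B \otimes_A B \to B \to 0
\end{equation*}
are induced from the perfect $A$-bimodules $M$ and $A$.

The morphism $f$ induces an endomorphism $f_B$ of the perfect $B$-module $E \otimes_A B$, whose $n$-th power is induced by $f^{(n)}$. So $\tau(f_B) = 0$ by Theorem~\ref{theorem-trace}. By naturality, $\tau(f_B)$ is the image of $\tau(f)$ under $\HH_0(A,M) \to \HH_0(B)$. This map is injective. Indeed, projecting to the commutator quotient and then to its part of tensor degree one gives a composite
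\begin{equation*}
\HH(A,M) \to \HH(B) \to B/[B,B] \to M/[A,M],
\end{equation*}
which is a quasi-isomorphism because $M$ is cofibrant. Hence $\tau(f) = 0$, and therefore $\tau(\eta_E \circ f) = \eta_* \tau(f) = 0$.

\eqref{twisted-divergent} By \eqref{amplitude}, $\Hom(E, \Phi^n(E)) = 0$ for $n \gg 0$, so every $f \colon E \to \Phi(E)$ is nilpotent. By \eqref{twisted-bounded}, $\eta_E$ lies in the kernel of the perfect pairing \eqref{serre-pairing}.
\end{proof}

When $\Phi$ has finite order, nilpotence is detected by Fitting's lemma.

\begin{lemma}
\label{lemma-fitting}
Let $\calD$ be a smooth proper category and $\Phi$ an autoequivalence with $\Phi^q \cong \id$ for some $q > 0$. If $E$ is indecomposable, then every $f \colon E \to \Phi(E)$ is either nilpotent or an isomorphism.
\end{lemma}

\begin{proof}
The isomorphism $\Phi^q \cong \id$ identifies $f^{(q)}$ with an element $g$ of the finite-dimensional local algebra $\End(E)$, and $f^{(nq)}$ with $g^n$. If $f$ is not nilpotent, then $g$ is invertible, so $f$ is a split monomorphism. Its target is indecomposable, so it is an isomorphism.
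\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Application to Calabi--Yau dimension}
\label{section-fCY}

To compare two categories, we apply Theorem~\ref{theorem-twisted} to the category of functors between them. This yields the remaining results of the introduction.

\subsection{Inequalities for Serre dimensions}

\begin{proposition}
\label{proposition-comparison}
Let $F \colon \cA \to \cC$ be a functor between smooth proper categories. Let $\Theta$ be an endofunctor of $\cA$ and $\eta \colon \Theta \to \rS_{\cA}$ a natural transformation, such that $F\eta$ is a nonzero morphism of $\Fun(\cA, \cC)$. Then
\begin{equation*}
\liminf_{n \to \infty} \frac{e(\Theta^n)}{n} \leq \uS(\cC).
\end{equation*}
\end{proposition}

\begin{proof}
Let $\Phi$ be the endofunctor $G \mapsto \rS_{\cC} \circ G \circ \Theta$ of $\calD = \Fun(\cA, \cC)$. Its bimodule is the external tensor product of those of $\Theta$ and $\rS_{\cC}$, so
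\begin{equation*}
e(\Phi^n) = e(\Theta^n) + e(\rS_{\cC}^n).
\end{equation*}
By \eqref{serre-fun}, $\eta$ induces a natural transformation $\widetilde{\eta} \colon \Phi \to \rS_{\calD}$, with $\widetilde{\eta}_F = \rS_{\cC} F \eta \neq 0$. If the inequality failed we would have $e(\Phi^n) \to +\infty$, contradicting Theorem~\ref{theorem-twisted}\eqref{twisted-divergent}.
\end{proof}

The natural transformations we need are supplied by Serre duality in $\Fun(\cA, \cA)$. By \eqref{serre-fun} its Serre functor takes $\rS_{\cA}^{-1}$ to $\rS_{\cA}$, so
\begin{equation}
\label{dual-HH}
\Hom(\rS_{\cA}^{-1}[j], \rS_{\cA}) \cong \Hom(\rS_{\cA}^{-1}, \rS_{\cA}^{-1}[j])^{\vee} \cong \HH^j(\cA)^{\vee}.
\end{equation}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem-serre-dimension}}]
For the first inequality, apply Proposition~\ref{proposition-comparison} to the functor $\Perf(\bk) \to \cC$ given by a nonzero object, with $\Theta$ and $\eta$ the identity.

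For the second, let $F \colon \cA \to \cC$ be the inclusion. Since $\HH^0(\cA) \neq 0$, there is a nonzero $\eta \colon \rS_{\cA}^{-1} \to \rS_{\cA}$ by \eqref{dual-HH}. The right adjoint $F^!$ satisfies $F^! F \cong \id_{\cA}$, so $F\eta \neq 0$. Now apply Proposition~\ref{proposition-comparison} with $\Theta = \rS_{\cA}^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem-intro}}]
Let $\cA$ be the subcategory, so that $\lS(\cA) = \uS(\cA) = \delta$. The first inequality of Theorem~\ref{theorem-serre-dimension}, applied to $\cA$ itself, gives $\delta \geq 0$. If $G$ generates $\Perf(X)$, the complexes $\RHom(G, G \otimes \omega_X^n)$ are bounded below uniformly in $n$. Hence $\uS(\Perf(X)) \leq \dim X$, and the second inequality gives $\delta \leq \dim X$.
\end{proof}

\begin{corollary}
\label{corollary-HH}
Let $\cC$ be a nonzero smooth proper category. If $\HH_i(\cC) \neq 0$, then $|i| \leq \uS(\cC)$. If $\HH^j(\cC) \neq 0$, then
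\begin{equation*}
\lS(\cC) - \uS(\cC) \leq j \leq 2\,\uS(\cC).
\end{equation*}
\end{corollary}

\begin{proof}
Take $F = \id_{\cC}$ in Proposition~\ref{proposition-comparison}. If $\HH_i(\cC) \neq 0$, then by \eqref{HH-duality} both $\Theta = [i]$ and $\Theta = [-i]$ admit a nonzero map to $\rS_{\cC}$, which gives the first claim. If $\HH^j(\cC) \neq 0$, then $\Theta = \rS_{\cC}[-j]$ admits a nonzero map to $\rS_{\cC}$, and so does $\Theta = \rS_{\cC}^{-1}[j]$ by \eqref{dual-HH}. These give $j - \uS(\cC) \leq \uS(\cC)$ and $\lS(\cC) - j \leq \uS(\cC)$ respectively.
\end{proof}

\subsection{Fractional Calabi--Yau categories}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem-fCY}}]
Part \eqref{fCY-bounds} is a special case of Corollary~\ref{corollary-HH}. In the other parts we use Theorem~\ref{theorem-twisted}\eqref{twisted-bounded} for an autoequivalence $\Phi$ of finite order, for which $e(\Phi^n)$ is periodic and hence bounded.

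\eqref{fCY-etale} On $\calD = \Fun(\cC, \cC)$, the autoequivalence $\Phi(G) = \rS_{\cC} \circ G \circ \rS_{\cC}^{-1}$ has finite order and fixes the object $\id_{\cC}$. It therefore acts on the commutative finite-dimensional algebra $\HH^0(\cC)$ and preserves its nilradical. So an element $z$ of the nilradical is nilpotent also as a morphism $\id_{\cC} \to \Phi(\id_{\cC})$.

As in the proof of Proposition~\ref{proposition-comparison}, each $\eta \colon \rS_{\cC}^{-1} \to \rS_{\cC}$ induces $\widetilde{\eta} \colon \Phi \to \rS_{\calD}$, whose value at $\id_{\cC}$ is $\rS_{\cC}\eta$. Hence $\tr(\rS_{\cC}\eta \circ z) = 0$. Every morphism $\id_{\cC} \to \rS_{\cC}^2 = \rS_{\calD}(\id_{\cC})$ has the form $\rS_{\cC}\eta$, so $z = 0$ by Serre duality. Thus $\HH^0(\cC)$ is reduced. The same holds after every extension of $\bk$, so it is \'etale.

\eqref{fCY-zero} Now $\rS_{\cC}$ has finite order, and we take $\Phi = \rS_{\cC}$ and $\eta = \id$. Let $f \colon E \to E'$ be a nonzero morphism between indecomposable objects, and choose $g \colon E' \to \rS_{\cC}E$ with $\tr(gf) \neq 0$. Then $gf$ is not nilpotent, so it is an isomorphism by Lemma~\ref{lemma-fitting}. Hence $f$ is a split monomorphism, and so an isomorphism.

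Choose a generator of $\cC$ which is a sum of indecomposable objects, no two of which are isomorphic up to shift. By properness, none of them is isomorphic to a nontrivial shift of itself. So the endomorphism dg algebra $A$ of the generator has cohomology only in degree $0$, where it is a product of division algebras. A smooth finite-dimensional semisimple algebra is separable.

\eqref{fCY-strict} By Theorem~\ref{theorem-serre-dimension}, it suffices to show that $\cA = \cC$ if $\cA$ has dimension $\delta$. The primitive idempotents of $\HH^0(\cA)$ split $\cA$ into completely orthogonal summands, each admissible in $\cC$ and fractional Calabi--Yau of dimension $\delta$. Replacing $\cA$ by one of them, we may assume that $\HH^0(\cA)$ is local. The inclusion $F$ is then an indecomposable object of $\calD = \Fun(\cA, \cC)$, since $\End(F) \cong \HH^0(\cA)$.

Because the two dimensions agree, $\Phi(G) = \rS_{\cC} \circ G \circ \rS_{\cA}^{-1}$ has finite order. As in the proof of Theorem~\ref{theorem-serre-dimension}, there is $\widetilde{\eta} \colon \Phi \to \rS_{\calD}$ with $\widetilde{\eta}_F \neq 0$. Choose $f \colon F \to \Phi(F)$ with $\tr(\widetilde{\eta}_F \circ f) \neq 0$. Then $f$ is not nilpotent, so it is an isomorphism by Lemma~\ref{lemma-fitting}. Thus $F \circ \rS_{\cA} \cong \rS_{\cC} \circ F$, and $\rS_{\cC}(\cA) = \cA$. By Serre duality the left and right orthogonals of $\cA$ coincide, so $\cC$ is the completely orthogonal sum of $\cA$ and $\cA^{\perp}$. As $\cC$ is indecomposable, $\cA = \cC$.
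\end{proof}

\begin{example}
Let $X \subset \bP^{n+1}$ be a smooth hypersurface of degree $n+1$, where $n \geq 2$. By \cite[Corollary 4.1]{kuznetsov-CY}, the category $\cA_X$ defined by $\Perf(X) = \langle \cA_X, \cO_X \rangle$ is fractional Calabi--Yau of dimension
\begin{equation*}
\frac{(n+2)(n-1)}{n+1} = n - \frac{2}{n+1} > n - 1.
\end{equation*}
By Theorem~\ref{theorem-intro}, $\cA_X$ is not a semiorthogonal component of any smooth proper variety of dimension less than $n$.
\end{example}

\begin{example}
Let $A$ be the path algebra of the quiver $\bullet \to \bullet$, which is fractional Calabi--Yau of dimension $1/3$. The Hochschild homology of $A^{\otimes m}$ is concentrated in degree $0$, so its range of degrees puts no restriction on a variety $X$ containing $\Perf(A^{\otimes m})$ as an admissible subcategory. Theorem~\ref{theorem-intro} shows that $\dim X \geq m/3$, in every characteristic.
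\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
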